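\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\st}{\mathrm{star}}
\newcommand{\lk}{\mathrm{link}}
\newcommand{\proj}{\mathrm{proj}}
\title{Coarse embeddings between right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In this article, we prove that no algorithm decides whether one right-angled Artin group coarsely embeds into another, even when the first group is fixed and both are two-dimensional. More precisely, we construct a triangle-free graph $\Gamma$ and, from every set of Wang tiles, a triangle-free graph $\Lambda$ such that $A(\Gamma)$ embeds isometrically into $A(\Lambda)$ if the tiles tile the plane, and does not embed coarsely otherwise. The proof relies on a rigidity theorem valid in all dimensions: every coarse embedding of $\Z^n$ into an $n$-dimensional CAT(0) cube complex is a quasi-isometric embedding, and its image is uniformly close to a union of boundedly many flat boxes.
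\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{right-angled Artin group} $A(\Gamma)$ of a finite graph $\Gamma$ has one generator for each vertex, and its defining relations say that adjacent vertices commute. Its standard Cayley graph is the one-skeleton of a CAT(0) cube complex $X(\Gamma)$. The dimension of this complex, also called the dimension of $A(\Gamma)$, is the largest size of a complete subgraph of $\Gamma$. One would like to read from two graphs whether one of the two groups fits inside the other. A flexible way to make sense of this is through \emph{coarse embeddings}, i.e.\ maps $f$ satisfying
$$\varphi_-(d(x,y)) \leq d(f(x),f(y)) \leq \varphi_+(d(x,y))$$
for some non-decreasing unbounded \emph{control functions} $\varphi_\pm$. Injective morphisms and quasi-isometric embeddings are both examples. This leads to three questions about finite graphs $\Gamma$ and $\Lambda$:
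\begin{description}
\item[(Embedding Problem)] Does $A(\Lambda)$ contain a copy of $A(\Gamma)$ as a subgroup?
\item[(Quasi-isometric Embedding Problem)] Does $A(\Gamma)$ embed quasi-isometrically into $A(\Lambda)$?
\item[(Coarse Embedding Problem)] Does $A(\Gamma)$ embed coarsely into $A(\Lambda)$?
\end{description}
When $\Lambda$ is triangle-free, the first question has a combinatorial answer, due to Kim and Koberda \cite{KK}, and Casals-Ruiz showed that this answer can be computed \cite{CR}. For the second question, Rull embedded $A(\Gamma)$ into a product of $n$ free groups whenever $\Gamma$ is $n$-colourable \cite{Rull}. Recently, Bader, Bensaid, and Petyt developed a rigidity theory for quasi-isometric embeddings between groups of the same dimension \cite{BBPa,BBPb}, and they settled the case of cycles \cite{BBPc}.

Our subject is the third question. Bensaid, Genevois, and Tessera obtained obstructions to coarse embeddings from coarse separation \cite{BGTa}. They also showed that being coarsely separated by a family of subexponential growth \cite{BGTa}, or by an abelian subgroup of a given rank \cite{BGTb}, amounts to a simple condition on the defining graph. Can coarse embeddability be read from the graphs as well?

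One should keep in mind that coarse embeddings can be very far from quasi-isometric ones. A parabola already provides a distorted copy of $\Z$ in $\Z^2$. More strikingly, every $n$-dimensional right-angled Artin group has asymptotic dimension at most $n$ \cite{Wright}, so it coarsely embeds into a product of $n+1$ trees \cite{Dra}, however complicated its graph may be. This might suggest that the Coarse Embedding Problem has a simple answer. Our main result shows that it does not, even in dimension two.

\begin{thm}\label{thm:Main}
There exist a finite triangle-free graph $\Gamma$ and an algorithm that turns every non-empty finite set $\mathcal{T}$ of Wang tiles into a finite triangle-free graph $\Lambda$ for which the following are equivalent:
\begin{itemize}
\item[(i)] $A(\Gamma)$ coarsely embeds into $A(\Lambda)$;
\item[(ii)] $A(\Gamma)$ quasi-isometrically embeds into $A(\Lambda)$;
\item[(iii)] $A(\Gamma)$ isometrically embeds into $A(\Lambda)$, for the standard word metrics;
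\item[(iv)] $\mathcal{T}$ tiles the plane.
\end{itemize}
\end{thm}

A \emph{Wang tile} is a unit square with coloured sides. The set $\mathcal{T}$ \emph{tiles the plane} if there is a map $\Z^2 \to \mathcal{T}$ for which neighbouring tiles have the same colour along their common side. Berger proved that this property is undecidable \cite{Berger}. Therefore:

\begin{cor}
There is a two-dimensional right-angled Artin group $A(\Gamma)$ such that no algorithm decides, given a finite triangle-free graph $\Lambda$, whether $A(\Gamma)$ coarsely embeds into $A(\Lambda)$.
\end{cor}

The dimension is optimal, since one-dimensional right-angled Artin groups are free. The phenomenon is also purely geometric: the Embedding Problem is decidable for the same groups, and in Theorem~\ref{thm:Main} the group $A(\Gamma)$ is never virtually a subgroup of $A(\Lambda)$ (Remark~\ref{rem:Virtual}). The closest undecidability result that we can cite is due to Kunc \cite{Kunc}, and concerns injective morphisms between partially commutative monoids.

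The difficulty in Theorem~\ref{thm:Main} is to extract a tiling from a map whose distortion is arbitrary. We do so thanks to the next theorem. A \emph{box} in a CAT(0) cube complex is a convex subcomplex isomorphic to a product of intervals, each of which may be bounded or not.

\begin{thm}\label{thm:Flats}
Let $X$ be a CAT(0) cube complex of dimension $n \geq 1$ and $f : \Z^n \to X$ a coarse embedding. Then $f$ is a quasi-isometric embedding. Moreover, its image is within Hausdorff distance $C$ of a union of at most $C$ boxes of dimension $n$, where $C$ depends only on $n$ and on the control functions.
\end{thm}

For maps that are assumed to be quasi-isometric embeddings, the description of the image goes back to Bestvina, Kleiner, and Sageev when $n=2$ \cite{BKS}, and to Huang in general \cite{Huang}; see \cite{BHS,Bow} for generalisations and uniform bounds. Like \cite{BKS,Huang}, we work with the support of a top-dimensional cycle. These works use the quasi-isometric assumption to bound the volume growth of the support. We replace that step with a packing argument on rays, which needs no bound on the distortion.

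Theorem~\ref{thm:Flats} makes coarse embeddings between right-angled Artin groups of equal dimension rigid. Given $n \geq 2$, say that a finite graph is \emph{$n$-branching} if all its maximal complete subgraphs have $n$ vertices and if every complete subgraph with $n-1$ vertices lies in at least two of them. A box isomorphic to $[0,\infty)$ is a \emph{singular ray}, and a box isomorphic to $[0,\infty)^n$ is an \emph{orthant}.

\begin{thm}\label{thm:Rigid}
Let $\Gamma$ be an $n$-branching graph, $X$ an $n$-dimensional CAT(0) cube complex, and $f : A(\Gamma) \to X$ a coarse embedding. For all $g \in A(\Gamma)$ and $c \in V(\Gamma)$, the set $\{f(gc^k) \mid k \geq 0\}$ is at finite Hausdorff distance from a singular ray. If $c_1, \ldots, c_n$ span a complete subgraph, then the $n$ rays associated to $(g,c_1), \ldots, (g,c_n)$ can be chosen to be the axes of an orthant.
\end{thm}

The idea of exploiting branching comes from \cite{BBPa,BBPb}, where statements of this kind are proved for quasi-isometric embeddings, together with the resulting chromatic obstruction. In our setting, this obstruction determines how many trees a coarse embedding requires.

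\begin{cor}\label{cor:Trees}
Let $\Gamma$ be an $n$-branching graph. The least number of trees whose product coarsely contains $A(\Gamma)$ is $n$ if $\Gamma$ is $n$-colourable, and $n+1$ otherwise.
\end{cor}

\section{Cube complexes}

In this section, we collect what we need about CAT(0) cube complexes. Distances are always measured between vertices in the one-skeleton, so they count separating hyperplanes. We write $A^{+R}$ for the $R$-neighbourhood of $A$. Given two convex subcomplexes $A$ and $B$, the following facts are standard (see for instance \cite{HHS,Huang}):
\begin{itemize}
\item Every vertex $x$ has a \emph{gate} in $A$, namely a vertex of $A$ that lies on a geodesic from $x$ to any vertex of $A$. The gate map is $1$-Lipschitz.
\item The gates in $A$ of the vertices of $B$ span a convex subcomplex $\proj_A(B)$. Its vertices are those of $A$ at distance $d(A,B)$ from $B$, and the hyperplanes crossing it are those crossing both $A$ and $B$.
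\item A shortest path from $A$ to $B$ crosses exactly the hyperplanes separating $A$ from $B$.
\item Pairwise crossing hyperplanes that all cross $A$ are dual to a cube of $A$.
\end{itemize}
Note also that a convex subcomplex of a box is a sub-box, possibly of smaller dimension.

\begin{lemma}\label{lem:Gate}
Let $A,B$ be two convex subcomplexes. Then $A^{+R} \cap B^{+R} \subset \proj_A(B)^{+3R}$ for every $R \geq 0$. Moreover, any $x \in A$ and $y \in B$ are joined by a geodesic contained in $(A \cup B)^{+d(A,B)}$.
\end{lemma}

\begin{proof}
If a vertex is within distance $R$ of both $a \in A$ and $b \in B$, then the gate of $b$ in $A$ is within distance $2R$ of $a$. This gives the first assertion. For the second one, let $y'$ be the gate of $x$ in $B$ and $x'$ the gate of $y'$ in $A$. Then $d(x,y)=d(x,x')+d(x',y')+d(y',y)$ and $d(x',y')=d(A,B)$.
\end{proof}

A \emph{singular line} is a box isomorphic to $\R$. An edge-path without backtracking is convex if and only if no two consecutive edges span a square. Two singular rays are \emph{asymptotic} if they are at finite Hausdorff distance.

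\begin{lemma}\label{lem:Rays}
Let $\rho, \rho'$ be two singular rays. Either they are asymptotic and they cross the same hyperplanes up to finitely many, or there is a constant $D$ such that $d(\rho(t),\rho'(t')) \geq t+t'-D$ for all $t,t'$. Two singular lines whose two ends are respectively asymptotic cross exactly the same hyperplanes.
\end{lemma}

\begin{proof}
If infinitely many hyperplanes cross both rays, then $\proj_\rho(\rho')$ and $\proj_{\rho'}(\rho)$ are subrays, and the first alternative holds. Otherwise, discard the finitely many hyperplanes that cross both rays or that separate $\rho(0)$ from $\rho'(0)$. Every other hyperplane crossing $\rho[0,t]$ or $\rho'[0,t']$ separates $\rho(t)$ from $\rho'(t')$, so the second alternative holds. For the two lines, the projection of each one on the other is convex and contains both ends, so it is the whole line.
\end{proof}

\section{Coarse flats}

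The goal of this section is to prove Theorem~\ref{thm:Flats}. We fix $X$ and $f$ as in its statement, and we call a quantity \emph{uniform} if it is bounded in terms of $n$ and the control functions. For a vertex $x$ of $X$, let $q(x) \in \Z^n$ be a point minimising $d(x,f(q(x)))$. On any uniform neighbourhood of $f(\Z^n)$, the map $q$ sends adjacent vertices to uniformly close points.

\begin{lemma}\label{lem:Support}
There exists a set $S$ of $n$-cubes of $X$, whose union is at uniform Hausdorff distance from $f(\Z^n)$, such that every $(n-1)$-cube is a face of an even number of cubes of $S$.
\end{lemma}

\begin{proof}
We use cellular chains with coefficients in $\Z/2\Z$ and the standard cubulation of $\R^n$. For a cube $\sigma$ of $\R^n$, let $Z(\sigma)$ be the convex hull of the images of its vertices. This is a finite contractible subcomplex of uniform diameter. Let $Z$ be the union of the $Z(\sigma)$. The acyclic carrier lemma yields a chain map $f_\#$ from $\R^n$ to $Z$ that extends $f$ and is carried by the $Z(\sigma)$. Using convex hulls in $\R^n$, we get in the same way a chain map $q_\#$ from $Z$ to $\R^n$ that extends $q$. We also get a chain homotopy $h$ from $q_\# f_\#$ to the identity such that $h(\sigma)$ is uniformly close to $\sigma$ for every cube $\sigma$.

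Since $f$ is a coarse embedding, a bounded subset of $X$ meets only finitely many $Z(\sigma)$. So these three maps extend to locally finite chains. Let $[\R^n]$ be the sum of all the $n$-cubes of $\R^n$, and let $S$ be the support of the cycle $f_\#[\R^n]$. The parity condition holds, and $S$ lies in a uniform neighbourhood of $f(\Z^n)$. Because $\R^n$ has no $(n+1)$-cube,
$$q_\# f_\# [\R^n] = [\R^n] + \partial h [\R^n] + h \partial [\R^n] = [\R^n].$$
Thus every $n$-cube of $\R^n$ appears in $q_\#(Q)$ for some $Q \in S$. It follows that $f(\Z^n)$ lies in a uniform neighbourhood of $S$.
\end{proof}

From now on, $S$ also denotes the union of its cubes. Let $Q \in S$, and let $J_1, \ldots, J_n$ be the hyperplanes crossing $Q$. Fix an index $j$. By the parity condition, each of the two faces of $Q$ parallel to $J_j$ lies in another cube of $S$. We pass to the opposite face of that cube and repeat. This produces a bi-infinite row of cubes of $S$, i.e.\ a map $[0,1]^{n-1} \times \R \to S$. Two consecutive edges in the $\R$-direction are distinct. They cannot span a square, since the flag condition would then provide an $(n+1)$-cube.

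Consequently, our row contains a singular line through each vertex of $Q$, and these lines all cross the same set of hyperplanes, which we denote by $\mathcal{H}_j(Q)$. The members of $\mathcal{H}_j(Q)$ are nested, one of them is $J_j$, and all of them cross $J_i$ for $i \neq j$. In particular, the sets $\mathcal{H}_1(Q), \ldots, \mathcal{H}_n(Q)$ are pairwise disjoint. We make these choices once for each $Q \in S$, and we call $(\mathcal{H}_1(Q), \ldots, \mathcal{H}_n(Q))$ the \emph{type} of $Q$.

\begin{lemma}\label{lem:Packing}
The number of types is uniform.
\end{lemma}

\begin{proof}
Let $\rho_1, \ldots, \rho_N$ be pairwise non-asymptotic singular rays contained in $S$. The map $q$ is uniformly Lipschitz along these rays, and $f$ is uniformly Lipschitz. So it follows from Lemma~\ref{lem:Rays} that there is a uniform $L$ such that, for all sufficiently large $t$, the points $q(\rho_i(t))$ belong to the ball $B(0,Lt)$ of $\Z^n$ and are pairwise at distance at least $t/L$. Comparing volumes, we get a uniform bound $N_0$ on $N$. By Lemma~\ref{lem:Rays}, each $\mathcal{H}_j(Q)$ is determined by two asymptotic classes of singular rays of $S$. So there are at most $N_0^{2n}$ types.
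\end{proof}

\begin{lemma}\label{lem:Box}
The convex hull $B$ of the cubes of a given type $(\mathcal{H}_1, \ldots, \mathcal{H}_n)$ is an $n$-dimensional box.
\end{lemma}

\begin{proof}
Let $J$ be a hyperplane crossing $B$. It separates two vertices $x,x'$ that belong to cubes of our type. For each $j$, there are singular lines through $x$ and $x'$ that cross exactly the hyperplanes of $\mathcal{H}_j$. If $J \notin \mathcal{H}_j$, then $J$ separates these two lines, so $J$ crosses every member of $\mathcal{H}_j$.

This cannot happen for all $j$. Indeed, $J$ would then cross the $n$ hyperplanes dual to a cube of our type, and $X$ would have dimension at least $n+1$. So the hyperplanes crossing $B$ are partitioned into $n$ non-empty families, contained respectively in $\mathcal{H}_1, \ldots, \mathcal{H}_n$, and two hyperplanes from distinct families always cross. Hence $B$ is a product of $n$ cube complexes \cite[Lemma~2.5]{CS}. The hyperplanes of each factor are nested, so each factor is an interval.
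\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Flats}]
By Lemmas~\ref{lem:Packing} and~\ref{lem:Box}, $S$ is covered by $n$-dimensional boxes $B_1, \ldots, B_N$, where $N$ is uniform. Each non-empty intersection $B_k \cap B_l$ is a sub-box of $B_k$. Cut each factor of $B_k$ at the endpoints of the corresponding factors of all these sub-boxes. This divides $B_k$ into at most $(2N+1)^n$ boxes of dimension $n$, which we call \emph{pieces}.

Let $Q,Q'$ be two $n$-cubes of the same piece of $B_k$ that share an $(n-1)$-face $\phi$. Let $Q''$ be any cube of $S$ containing $\phi$, and choose $l$ such that $Q'' \subset B_l$. The sub-box $B_k \cap B_l$ contains $\phi$. Since we did not cut along $\phi$, it contains both $Q$ and $Q'$. In the box $B_l$, at most two $n$-cubes contain $\phi$, so $Q'' \in \{Q,Q'\}$. By the parity condition, $Q \in S$ if and only if $Q' \in S$. Therefore, $S$ is a union of pieces, which proves the second assertion of the theorem.

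Let $D$ be the largest distance between two of the finitely many pieces of $S$. According to Lemma~\ref{lem:Gate}, any two vertices of $S$ are joined by a geodesic of $X$ that stays in $S^{+D}$. On $S^{+D}$, the map $q$ sends adjacent vertices to boundedly close points. So $d(q(x),q(y))$ is bounded by a linear function of $d(x,y)$ for $x,y \in S$, and $f$ is a quasi-isometric embedding.
\end{proof}

\section{Right-angled Artin groups}

In this section, we prove Theorem~\ref{thm:Rigid} and Corollary~\ref{cor:Trees}. We use the following notation:
\begin{itemize}
\item $\lk(c)$ is the set of neighbours of a vertex $c$, and $\st(c):=\lk(c) \cup \{c\}$;
\item $\langle K \rangle$ is the subgroup generated by a set of vertices $K$. Its cosets span convex subcomplexes of $X(\Gamma)$.
\end{itemize}
Fix $\Gamma$, $X$, and $f$ as in Theorem~\ref{thm:Rigid}. We first extend Theorem~\ref{thm:Flats} to standard flats of smaller dimension.

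\begin{lemma}\label{lem:Cosets}
There is a constant $C$ such that, for every $g \in A(\Gamma)$ and every complete subgraph $K$ with $m \geq 1$ vertices, $f(g \langle K \rangle)$ is within Hausdorff distance $C$ of a union of at most $C$ boxes of dimension $\leq m$.
\end{lemma}

\begin{proof}
Call a convex subcomplex $Y$ of $X(\Gamma)$ \emph{$C$-tame} if $f(Y)$ is within Hausdorff distance $C$ of a union of at most $C$ boxes. Assume that $Y_1$ and $Y_2$ are $C$-tame and intersect. We claim that $Y_1 \cap Y_2$ is $C'$-tame, where $C'$ depends only on $C$ and on the control functions.

Let $P$ be the union of the boxes $\proj_{B_1}(B_2)$, where $B_i$ is one of the boxes associated to $Y_i$ and where $d(B_1,B_2) \leq 2C$. By Lemma~\ref{lem:Gate}, $f(Y_1 \cap Y_2) \subset P^{+3C}$. Conversely, a vertex of $P$ is within distance $3C$ of both $f(y_1)$ and $f(y_2)$ for some $y_1 \in Y_1$ and $y_2 \in Y_2$. Then $d(y_1,y_2)$ is bounded. Since $\proj_{Y_1}(Y_2)=Y_1 \cap Y_2$, Lemma~\ref{lem:Gate} shows that $y_1$ is boundedly close to $Y_1 \cap Y_2$. The claim follows.

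Now extend $K$ to a complete subgraph $K^+$ with $n$ vertices. For every $c \in K^+ \setminus K$, there is a complete subgraph with $n$ vertices that contains $K^+ \setminus \{c\}$ but not $c$. So $g \langle K \rangle$ is an intersection of at most $n$ cosets isometric to $\Z^n$. By Theorem~\ref{thm:Flats} and the claim, it is $C$-tame for a constant $C$ independent of $g$ and $K$.

Finally, assume that one of the resulting boxes contains a copy of $[0,L]^{m+1}$. Send each vertex of this copy to a point of $g \langle K \rangle \simeq \Z^m$ whose image is within distance $C$ of it. This map is Lipschitz and has fibres of bounded size, with constants independent of $g$ and $L$. Hence $L^{m+1} = O(L^m)$, so $L$ is bounded. Thus each box has at most $m$ long factors, and we can collapse its other factors to points at the cost of increasing $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Rigid}]
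By Lemma~\ref{lem:Cosets}, $f(g \langle c \rangle)$ lies in a neighbourhood of finitely many singular rays, which we may take pairwise non-asymptotic. These rays diverge by Lemma~\ref{lem:Rays}, and the sequence $(f(gc^k))_{k \geq 0}$ is Lipschitz and proper. So the sequence eventually stays close to a single ray, and it is at finite Hausdorff distance from that ray. This proves the first assertion.

Now let $c_1, \ldots, c_n$ span a complete subgraph. Identify $g \langle c_1, \ldots, c_n \rangle$ with $\Z^n$, so that $g c_j^k$ corresponds to $k e_j$. Apply Theorem~\ref{thm:Flats} to the restriction of $f$, and let $q$ be a coarse inverse of this restriction, as in the previous section. After cutting the boxes, we may assume that each of them either is an orthant or has a bounded factor. Boxes of the second kind have $O(r^{n-1})$ vertices in the ball $B(f(g),r)$. So, for every large integer $r$, some lattice point of $[r,2r]^n$ is sent within distance $C$ of one of the orthants. Fix an orthant $\mathcal{O} \simeq [0,\infty)^n$ that occurs for infinitely many $r$.

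The restriction of $q$ to $\mathcal{O}$ is a quasi-isometric embedding. By the Arzel\`a--Ascoli theorem, along a subsequence of these values of $r$, the maps $x \mapsto q(\lfloor rx \rfloor)/r$ converge locally uniformly to a bi-Lipschitz embedding
$$\theta : [0,\infty)^n \to \R^n.$$
By construction, $\theta(0)=0$ and the image of $\theta$ meets $[1,2]^n$. In what follows, a \emph{wall} is a subset of $\R^n$ or of $[0,\infty)^n$ obtained by fixing one coordinate.

\begin{claim}\label{claim:Walls}
The preimage under $\theta$ of a wall is contained in a finite union of walls.
\end{claim}

Consider the wall $\{y_i=t\}$, and set $\Pi_r := \{y \in \Z^n \mid y_i = \lfloor rt \rfloor\}$. By Lemma~\ref{lem:Cosets}, $f(\Pi_r)$ lies in the $C$-neighbourhood of at most $C$ boxes of dimension $\leq n-1$, where $C$ does not depend on $r$. No $n$ pairwise crossing hyperplanes cross such a box, so its projection on $\mathcal{O}$ is contained in a wall.

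If the $i$th coordinate of $\theta(x)$ equals $t$, then the vertex $\lfloor rx \rfloor$ of $\mathcal{O}$ is at distance $o(r)$ from $f(\Pi_r)$. Since the gate map is $1$-Lipschitz, this vertex is at distance $o(r)$ from one of these at most $C$ walls. Rescale the walls by $1/r$, and pass to a subsequence along which each of them either converges or escapes to infinity. Then every such $x$ lies on one of the limit walls. Claim~\ref{claim:Walls} is proved.

\begin{claim}\label{claim:Product}
Up to permuting the factors of $\mathcal{O}$, the map $\theta$ has the form $x \mapsto (\theta_1(x_1), \ldots, \theta_n(x_n))$.
\end{claim}

By invariance of domain, $\theta$ is open on $U:=(0,\infty)^n$. Fix $x \in U$. By Claim~\ref{claim:Walls}, there is an open cube $N \subset U$ centred at $x$ in which the preimage of the $n$ walls through $\theta(x)$ is contained in the union of the $n$ walls through $x$. These walls respectively cut $\R^n$ and $N$ into $2^n$ open \emph{sectors}. Each sector of $N$ is connected, so it is sent into a sector of $\R^n$. Since $\theta(N)$ is a neighbourhood of $\theta(x)$ and the sectors are dense in $N$, every sector of $\R^n$ is reached. We get a bijection between sectors.

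Two distinct sectors are separated by a single wall if and only if some point in both closures has a neighbourhood contained in the union of these closures. Since $\theta$ is open and continuous, our bijection preserves this relation. So it is an automorphism of the one-skeleton of the $n$-cube, and it permutes the parallelism classes of edges. In other words, there is a permutation $\pi_x$ such that, near $x$, the map $\theta$ sends the $j$th wall through $x$ into the $\pi_x(j)$th wall through $\theta(x)$.

An open subset of a wall cannot be embedded into the intersection of two transverse walls. So $\pi_x(j)$ is locally constant, hence constant, as $x$ moves in $U$ with $x_j$ fixed. If two points $x,x' \in U$ differ in a single coordinate, then $\pi_x$ and $\pi_{x'}$ agree on $n-1$ indices, so they are equal. Thus $\pi_x$ does not depend on $x$, and we may assume that it is the identity. The $j$th coordinate of $\theta$ then depends only on $x_j$. This holds on $U$, and on $[0,\infty)^n$ by continuity. Claim~\ref{claim:Product} is proved.

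Each $\theta_j$ is continuous and injective, vanishes at $0$, and takes a positive value. So $\theta(e_j)=a_je_j$ for some $a_j>0$. If $\rho_j$ denotes the $j$th axis of $\mathcal{O}$, this means that, along our subsequence, $\rho_j(r)$ is at distance $o(r)$ from $f(g c_j^{\lfloor a_j r \rfloor})$. Hence it is at distance $o(r)$ from the singular ray associated to $(g,c_j)$. By Lemma~\ref{lem:Rays}, this ray is asymptotic to $\rho_j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Trees}]
Since $A(\Gamma)$ contains $\Z^n$, at least $n$ trees are needed, by asymptotic dimension. By \cite{Wright,Dra}, $n+1$ trees always suffice. By \cite{Rull}, $n$ trees suffice if $\Gamma$ is $n$-colourable.

Conversely, assume that $A(\Gamma)$ coarsely embeds into a product of $n$ trees. A singular ray in such a product moves in a single factor, which depends only on the asymptotic class of the ray. The axes of an orthant move in distinct factors. Colour each vertex $c$ of $\Gamma$ with the factor of the ray associated to $(1,c)$. By Theorem~\ref{thm:Rigid}, this is a proper colouring.
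\end{proof}

\section{Switches}\label{sec:Switches}

We now construct the graphs of Theorem~\ref{thm:Main}. The idea is as follows. A coarse embedding will assign to each element of $A(\Gamma)$ a copy of $\Gamma$ in $\Lambda$, which encodes a tile. Each of these copies has some extra edges. An extra edge at a vertex $x$ cannot persist along a coset of $\langle x \rangle$, so the copy is forced to change, and the only changes available are those that lay a matching tile.

\paragraph{The source.} Consider four symbols $u, \bar{u}, v, \bar{v}$, called \emph{switches}, with the convention that $\bar{\bar{w}}=w$. Each switch $w$ provides two \emph{active} vertices $w_0$ and $w_1$. The eight pairs of the form $\{w_i, \bar{w}_j\}$ are called \emph{special}.

\begin{definition}
The graph $\Delta$ is obtained from the eight active vertices by adding:
\begin{itemize}
\item the four edges $\{u_i,v_j\}$;
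\item a vertex $z$ and, for each active vertex $x$, a vertex $x^*$ adjacent to $x$ and to $z$;
\item for each special pair $\{x,y\}$, two paths $x,a,b,y$ and $x,a',b',y$ of length three with new interior vertices, called the \emph{bridges} of the pair.
\end{itemize}
The graph $\Delta^+$ is obtained from $\Delta$ by turning every special pair into an edge.
\end{definition}

Both graphs are connected and triangle-free, and they have minimal degree at least two. We rigidify them with a standard device from the theory of graph morphisms (compare with \cite{HN}). A \emph{morphism} of graphs is a map between vertex sets that sends edges to edges.

\begin{lemma}\label{lem:Pin}
By adding the same new vertices and edges to $\Delta$ and to $\Delta^+$, one can obtain finite graphs $\Gamma \subset \Gamma^+$ such that:
\begin{itemize}
\item $\Gamma^+$ is triangle-free and $\Gamma$ has minimal degree at least two;
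\item no new edge joins two vertices of $\Delta$, and no new vertex has two neighbours in $\Delta$;
\item every morphism $\Gamma \to \Gamma^+$ fixes each vertex of $\Delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Erd\H{o}s proved that there are finite graphs with arbitrarily large girth and chromatic number \cite{Erdos}. So we can choose inductively triangle-free graphs $\Theta_1, \Theta_2, \ldots$ whose chromatic numbers increase and exceed $|V(\Delta)|$, and such that the girth of $\Theta_{j+1}$ exceeds $|V(\Theta_j)|$. We take them \emph{critical}, meaning that removing any vertex decreases the chromatic number. Then each $\Theta_j$ is connected, it has minimal degree at least two, and its endomorphisms are bijective. There is no morphism from $\Theta_j$ to $\Delta^+$, nor to $\Theta_i$ for $i<j$, because of chromatic numbers. There is none to $\Theta_i$ for $i>j$ either, because its image would be a forest.

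Assign to each vertex $c$ of $\Delta$ two of these graphs, $\Theta_c^+$ and $\Theta_c^-$, using each graph at most once. Let $M$ be larger than all their diameters. Join $c$ to one vertex of each of $\Theta_c^+$ and $\Theta_c^-$ by a path of length $M$. This defines $\Gamma$ and $\Gamma^+$, and the first two items are clear.

Let $\psi : \Gamma \to \Gamma^+$ be a morphism, and let $\Theta$ be one of the attached graphs. The subgraph $\psi(\Theta)$ is connected and has diameter $<M$. So it is contained in the union of a graph $P$, which is either $\Delta^+$ or one of the attached graphs, with some paths hanging from $P$. Folding each of these paths onto an edge of $P$ yields a morphism $\Theta \to P$. Hence $P=\Theta$, and $\psi$ is injective on $\Theta$. Then $\psi(\Theta)$ has minimal degree at least two, so it does not enter the hanging path. We get $\psi(\Theta) \subset \Theta$.

Therefore, the path of length $2M$ from $\Theta_c^+$ to $\Theta_c^-$ is sent to a walk of length $2M$ between the same two subgraphs. The midpoint of such a walk is $c$, so $\psi(c)=c$.
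\end{proof}

We fix $\Gamma$ and $\Gamma^+$ once and for all. Notice that $\Gamma$ is $2$-branching.

\paragraph{The target.} Let $\mathcal{T}$ be a non-empty finite set of Wang tiles. A \emph{state} is a pair $s=(t,\beta)$, where $t \in \mathcal{T}$ and $\beta : \{u,\bar{u},v,\bar{v}\} \to \{0,1\}$. The active vertex $w_i$ is \emph{armed} in $s$ if $\beta(w)=i$. So each switch has exactly one armed vertex. To each vertex $c$ of $\Gamma$, we associate a function $\lambda_c$ on states, called its \emph{reading}:
\begin{itemize}
\item $\lambda_z(s):=s$;
\item $\lambda_{w_i}(s):= \beta(\bar{w})$;
\item $\lambda_a:=\lambda_x$ if $a$ is an interior vertex of a bridge and $x$ is its active neighbour;
\item $\lambda_{x^*}(s):=(\lambda_x(s),\kappa_x(s))$ for every active vertex $x$;
\item $\lambda_c$ is constant if $c \notin \Delta$.
\end{itemize}
Here, $\kappa_{u_i}(s)$ is the east colour of $t$ if $u_i$ is armed, and its west colour otherwise. Similarly, $\kappa_{v_i}(s)$ is the north colour of $t$ if $v_i$ is armed, and its south colour otherwise. For the four other active vertices, $\kappa_x$ is constant.

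\begin{definition}
The vertices of $\Lambda$ are the pairs $c[s]:=(c,\lambda_c(s))$, where $c \in V(\Gamma)$ and $s$ is a state. For every state $s$, we join $c[s]$ to $d[s]$ if $\{c,d\}$ is an edge of $\Gamma$, or if $\{c,d\}$ is a special pair whose two vertices are armed in $s$.
\end{definition}

This graph is finite and computable from $\mathcal{T}$. We record three of its properties.

\begin{lemma}\label{lem:Lambda}
The following statements hold.
\begin{itemize}
\item[(a)] The map $\pi : c[s] \mapsto c$ is a morphism $\Lambda \to \Gamma^+$. In particular, $\Lambda$ is triangle-free.
\item[(b)] If $c[s]$ and $d[s]$ are adjacent in $\Lambda$ but $c$ and $d$ are not adjacent in $\Gamma$, then $c$ and $d$ are active and armed in $s$.
\item[(c)] If $\{c,d\}$ is an edge of $\Gamma$ and $\lambda_d$ is a function of $\lambda_c$, then $d[s]$ is the only neighbour of $c[s]$ in $\pi^{-1}(d)$.
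\end{itemize}
\end{lemma}

\begin{proof}
Items (a) and (c) follow from the definition. In (b), the pair $\{c,d\}$ must be special, say $c=w_i$ and $d=\bar{w}_j$. The only edge of $\Lambda$ above it joins $(w_i,j)$ to $(\bar{w}_j,i)$. Hence $\beta(\bar{w})=j$ and $\beta(w)=i$.
\end{proof}

\section{Proof of Theorem~\ref{thm:Main}}

We keep the notation of Section~\ref{sec:Switches}. Edges and hyperplanes of $X(\Lambda)$ are labelled by vertices of $\Lambda$, and crossing hyperplanes have adjacent labels. We begin with the construction of embeddings. Our map is defined by following reduced words, as are the maps built for cycles in \cite{BBPc}.

Recall from \cite{HM} that two reduced words representing the same element differ by swapping consecutive commuting letters. Recall also that a word is reduced if and only if it has no subword $y^{\epsilon} \mu y^{-\epsilon}$ with $\epsilon = \pm 1$ and all the letters of $\mu$ in $\lk(y)^{\pm 1}$.

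\begin{prop}\label{prop:Build}
If $\mathcal{T}$ tiles the plane, then $A(\Gamma)$ isometrically embeds into $A(\Lambda)$.
\end{prop}

\begin{proof}
Fix a tiling $\tau : \Z^2 \to \mathcal{T}$. A \emph{configuration} is a pair $\omega=(p,\beta)$, where $p \in \Z^2$ and $\beta : \{u,\bar{u},v,\bar{v}\} \to \{0,1\}$. It determines the state $(\tau(p),\beta)$, and we write $c[\omega]$ for the corresponding vertex of $\Lambda$.

Each vertex $c$ of $\Gamma$ defines a transformation $\delta_c$ of the set of configurations. If $c=w_i$ is active and armed in $\omega$, then $\delta_c$ changes $\beta(w)$ to $1-i$; in addition, it moves $p$ one step east if $w=u$, and one step north if $w=v$. In all other cases, $\delta_c$ fixes $\omega$. Then:
\begin{itemize}
\item[(1)] $\delta_c$ and $\delta_d$ commute if $c$ and $d$ are adjacent in $\Gamma$;
\item[(2)] $c$ is not armed in $\delta_c\omega$;
\item[(3)] $d[\delta_c \omega]=d[\omega]$ for every $d \in \st(c)$.
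\end{itemize}
The first two items are immediate. For the third one, we may assume that $c=w_i$ is armed. The readings of $c$, of its active neighbours, and of its neighbours on bridges involve neither the tile nor $\beta(w)$. Readings outside $\Delta$ are constant. Finally, $\kappa_c$ is unchanged because $\tau$ is a tiling, so the reading of $c^*$ is unchanged too.

Fix a configuration $\omega_0$. Given $g \in A(\Gamma)$, written as a reduced word $c_1^{\epsilon_1} \cdots c_k^{\epsilon_k}$ with $\epsilon_i = \pm 1$, set $\omega_i:= \delta_{c_i} \omega_{i-1}$ and
$$\omega(g):= \omega_k, \qquad F(g):= c_1[\omega_0]^{\epsilon_1} \, c_2[\omega_1]^{\epsilon_2} \cdots c_k[\omega_{k-1}]^{\epsilon_k} \in A(\Lambda).$$
By (1) and (3), swapping two consecutive commuting letters changes neither $\omega(g)$ nor $F(g)$. So these are well-defined.

Consider an edge $\{g,gc\}$ of $X(\Gamma)$. One of its endpoints is farther from $1$ than the other. By (3), the configurations of its two endpoints have the same readings on $\st(c)$, and $F$ sends the edge to an edge labelled by $c[\omega(g)]$, with the same orientation. By (2), if $c$ is armed at an endpoint, then this endpoint is the one closer to $1$.

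Now fix $g,h \in A(\Gamma)$, and let $\gamma$ be a geodesic from $g$ to $h$ passing through the median of $1,g,h$. Along $\gamma$, the distance to $1$ first decreases and then increases. We claim that $F(\gamma)$ is a geodesic. Otherwise, its label contains a subword $y^\epsilon \mu y^{-\epsilon}$ with all the letters of $\mu$ in $\lk(y)^{\pm 1}$. Set $c:=\pi(y)$. Because $\gamma$ is labelled by a reduced word, some edge of $\gamma$ corresponding to a letter of $\mu$ has its label outside $\lk(c)$. Let $e$ and $e'$ be the first and the last such edges, possibly equal.

Let $d$ be the label of $e$, and let $g_0$ be its initial vertex. Between the edge corresponding to $y^\epsilon$ and the vertex $g_0$, the path $\gamma$ uses only letters of $\lk(c)$. So $c[\omega(g_0)]=y$. The edge $F(e)$ is labelled by $d[\omega(g_0)]$, which is adjacent to $y$. By Lemma~\ref{lem:Lambda}(b), $d$ is armed at $g_0$. So the distance to $1$ increases along $e$.

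Applying the same argument to the reverse of $\gamma$, we find that the distance to $1$ decreases along $e'$. Since $e'$ does not come before $e$, this contradicts the choice of $\gamma$. Thus $F$ is an isometric embedding.
\end{proof}

We now turn to the converse.

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Proposition~\ref{prop:Build} gives $(iv) \Rightarrow (iii)$, and $(iii) \Rightarrow (ii) \Rightarrow (i)$ holds by definition. It remains to prove $(i) \Rightarrow (iv)$, so let $f : A(\Gamma) \to A(\Lambda)$ be a coarse embedding. Since $\Gamma$ is $2$-branching and $X(\Lambda)$ is two-dimensional, Theorem~\ref{thm:Rigid} applies.

For $g \in A(\Gamma)$ and $c \in V(\Gamma)$, let $\xi(g,c)$ be the asymptotic class of the singular ray associated to $(g,c)$. Let $L(g,c) \subset V(\Lambda)$ be the non-empty set of labels that occur infinitely often along this ray. By Lemma~\ref{lem:Rays}, it depends only on $\xi(g,c)$.

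If $c$ and $d$ are adjacent, then $\xi(g,c)$ and $\xi(g,d)$ contain the two axes of an orthant. So every vertex of $L(g,c)$ is adjacent to every vertex of $L(g,d)$. Therefore, for a fixed $g$, any choice of one element in each $L(g,c)$ defines a morphism $\Gamma \to \Lambda$. Composing with $\pi$ and applying Lemma~\ref{lem:Pin}, we get $L(g,c) \subset \pi^{-1}(c)$ for every vertex $c$ of $\Delta$.

Choose a state $s(g)$ such that $z[s(g)] \in L(g,z)$. We apply Lemma~\ref{lem:Lambda}(c) successively to the edges from $z$ to $x^*$, from $x^*$ to $x$, and from $x$ into the bridges, for every active vertex $x$. This yields
$$L(g,c)= \{ c[s(g)] \} \quad \text{for every } c \in V(\Delta) \setminus \{z\}.$$
If $d \in \st(c)$, then $gc^k$ and $gdc^k$ are adjacent for every $k$, so $\xi(gd,c)=\xi(g,c)$. In particular,
\begin{equation}\label{eq:Constant}
\text{for } c \in V(\Delta) \setminus \{z\}, \text{ the map } g \mapsto \lambda_c(s(g)) \text{ is constant on each coset of } \langle \st(c) \rangle.
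\end{equation}
We say that an active vertex is \emph{armed at} $g$ if it is armed in $s(g)$.

\begin{claim}\label{claim:Two}
An active vertex $x$ is armed at no more than two elements of any coset of $\langle x \rangle$.
\end{claim}

Write $x=w_i$, and let $\mathcal{A}$ be the set of elements of our coset at which $x$ is armed. By \eqref{eq:Constant}, the reading of $x$ takes a constant value $j$ on the coset. Set $y:=\bar{w}_j$, and let $x,a,b,y$ and $x,a',b',y$ be the two bridges of $\{x,y\}$. At every $h \in \mathcal{A}$, the vertices $x,a,a'$ read $j$ and the vertices $y,b,b'$ read $i$. So, for each of these six vertices $c$, the vertex $\hat{c}:=c[s(h)]$ of $\Lambda$ does not depend on $h \in \mathcal{A}$. Moreover, $\hat{x}$ and $\hat{y}$ are adjacent, because $x$ and $y$ are both armed at $h$.

For such $c$ and $h$, the class $\xi(h,c)$ contains a ray labelled only by $\hat{c}$. Let $P(h,c)$ be the coset of $\langle \st(\hat{c}) \rangle$ that contains this ray. This coset depends only on $\xi(h,c)$: two asymptotic rays cross a common hyperplane, and the edges dual to a hyperplane labelled by $\hat{c}$ all lie in one coset of $\langle \st(\hat{c}) \rangle$. If $c$ and $d$ are consecutive on a bridge, then $P(h,c)$ and $P(h,d)$ intersect. Indeed, both contain every vertex that is far from the two axes in an orthant provided by Theorem~\ref{thm:Rigid}.

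Let $h,h' \in \mathcal{A}$. Since $x \in \st(a)$, we have $\xi(h,a)=\xi(h',a)$. So consecutive terms intersect in the sequence
$$P(h,y), \quad P(h,b), \quad P(h,a)=P(h',a), \quad P(h',b), \quad P(h',y).$$
Thus $P(h,y)$ is connected to $P(h',y)$ by a path with labels in $E:= \st(\hat{a}) \cup \st(\hat{b})$. Using the other bridge, it is also connected to $P(h',y)$ by a path with labels in $E':= \st(\hat{a}') \cup \st(\hat{b}')$. By construction of $\Gamma^+$, we have $\pi(E \cap E') \subset \{x,y\}$. Lemma~\ref{lem:Lambda}(c) then gives $E \cap E' \subset \{\hat{x}, \hat{y}\}$.

A hyperplane separating $P(h,y)$ from $P(h',y)$ crosses both paths, so its label is $\hat{x}$ or $\hat{y}$. Both belong to $\st(\hat{y})$. Hence a shortest path between our two cosets of $\langle \st(\hat{y}) \rangle$ has all its labels in $\st(\hat{y})$, which forces $P(h,y)=P(h',y)$.

In a coset of $\langle \st(\hat{y}) \rangle = \langle \hat{y} \rangle \times \langle \lk(\hat{y}) \rangle$, the rays labelled by $\hat{y}$ fall into two asymptotic classes. So $\xi(h,y)$ takes at most two values as $h$ ranges over $\mathcal{A}$. On the other hand, $x$ and $y$ are not adjacent in $\Gamma$. For distinct $h,h' \in \mathcal{A}$, the rays $(hy^k)_{k \geq 0}$ and $(h'y^k)_{k \geq 0}$ are therefore at infinite Hausdorff distance. Since $f$ is a coarse embedding, $\xi(h,y) \neq \xi(h',y)$. We conclude that $|\mathcal{A}| \leq 2$, which proves Claim~\ref{claim:Two}.

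We can now produce tilings. Fix $N \geq 1$ and $M>4N^2$, and choose $r_1, \ldots, r_N, r'_1, \ldots, r'_N$ independently and uniformly at random in $\{1, \ldots, M\}$. Reading the indices of $u$ and $v$ modulo $2$, set
$$g_{k,l}:= u_1^{r_1} u_2^{r_2} \cdots u_k^{r_k} \cdot v_1^{r'_1} v_2^{r'_2} \cdots v_l^{r'_l} \quad \text{for } 0 \leq k,l \leq N.$$
Since the $u_i$ commute with the $v_j$, we have $g_{k,l}=g_{k-1,l} u_k^{r_k} = g_{k,l-1} v_l^{r'_l}$ for $k,l \geq 1$. Conditioning on all the exponents except $r_k$, we deduce from Claim~\ref{claim:Two} that $u_k$ is armed at $g_{k,l}$ with probability at most $2/M$. The same bound holds for $v_l$. As $4N^2/M<1$, we can choose the exponents so that, for all $1 \leq k,l \leq N$, neither $u_k$ nor $v_l$ is armed at $g_{k,l}$.

Let $t_{k,l}$ be the tile of the state $s(g_{k,l})$. For $1 \leq k<N$ and $1 \leq l \leq N$, the vertex $u_{k+1}$ is armed at $g_{k,l}$ but not at $g_{k+1,l}$. These two elements lie in the same coset of $\langle u_{k+1} \rangle$. Applying \eqref{eq:Constant} to $c=u_{k+1}^*$, we find that the east colour of $t_{k,l}$ equals the west colour of $t_{k+1,l}$. In the same way, the north colour of $t_{k,l}$ equals the south colour of $t_{k,l+1}$. So $\mathcal{T}$ tiles an $N \times N$ square. Since $N$ is arbitrary, $\mathcal{T}$ tiles the plane by compactness.
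\end{proof}

\begin{remark}\label{rem:Virtual}
Whatever $\mathcal{T}$ is, no finite-index subgroup $H$ of $A(\Gamma)$ is isomorphic to a subgroup of $A(\Lambda)$. Indeed, an injective morphism $H \to A(\Lambda)$ would extend to an $H$-equivariant coarse embedding of $A(\Gamma)$. In the notation of the previous proof, we would have $L(h,c)=L(1,c)$ for every $h \in H$. The set $L(h,\bar{u}_0)$ determines which of $u_0$ and $u_1$ is armed at $h$. So some $u_i$ would be armed at every element of the infinite group $H \cap \langle u_i \rangle$, contradicting Claim~\ref{claim:Two}.
\end{remark}

\end{document}
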